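\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Lifetime of Cahn--Hilliard bubbles]{The lifetime of bubbles for the Cahn--Hilliard equation in two and three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how long a spherical droplet stays in place under the Cahn--Hilliard equation in a bounded domain of dimension two or three.
The initial data are only required to converge to a ball in $L^1$ and in energy as the interface width $\e$ tends to zero, at no prescribed rate.
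If the ball is at distance $\ell$ from the boundary, the solution stays close to it up to time $\exp(A/\e)$ for every $A<2\sqrt2\,\ell$.
For almost every position of the ball, this fails for every $A>2\sqrt2\,\ell$.
The proof extends the one-dimensional energy approach.
It rests on a lower bound for the energy, with exponentially small error, in a weak neighborhood of the ball, and on a matching upper bound in terms of the dissipation.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Bubbles in the Cahn--Hilliard equation}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a smooth, bounded, connected open set with outer normal $n$.
This paper deals with the \emph{Cahn--Hilliard equation}
\begin{equation}\label{CH}
	u_t=\Delta\mu,\qquad \mu=\mu[u]:=-\e\Delta u+\frac{W'(u)}\e,\qquad W(u)=\tfrac14(1-u^2)^2,
\end{equation}
with the boundary and initial conditions
\begin{equation}\label{BC}
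	\partial_nu=\partial_n\mu=0\quad\mbox{on }\partial\Omega,\qquad u(\cdot,0)=u_0^\e\in H^1(\Omega).
\end{equation}
The problem has a unique global solution.
It is continuous in $H^1$, smooth for $t>0$, and has constant mass $\int_\Omega u$ (see \cite{Miranville}).
Define the energy and the dissipation by
\begin{equation*}
	P_\e[u]:=\int_\Omega\Big[\frac\e2|\nabla u|^2+\frac{W(u)}\e\Big]dx,\qquad D[u]:=\int_\Omega|\nabla\mu|^2dx,
\end{equation*}
and let $\|\cdot\|_{-1}$ be the norm of the dual of $H^1(\Omega)$.
Solutions satisfy
\begin{equation}\label{diss}
	\frac d{dt}P_\e[u]=-D[u],\qquad \|u_t\|_{-1}\leq D[u]^{1/2}.
\end{equation}

We shall use the Modica--Mortola theorem \cite{Modica87,Sternberg}.
As $\e\to0$, sequences of bounded energy are precompact in $L^1$ and their limits take the values $\pm1$.
Moreover, $P_\e$ $\Gamma$-converges, also under a mass constraint, to $c_0$ times the perimeter in $\Omega$, where $c_0:=\int_{-1}^1\sqrt{2W}$.
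The limiting motion of the interface is the Mullins--Sekerka flow \cite{ABC}, for which every ball inside $\Omega$ is at rest.
For $\e>0$, a diffuse ball, or \emph{bubble}, feels the boundary through its tail and is expected to drift very slowly.

Fix a ball $B=B_R(0)$ with $\overline B\subset\Omega$ and set
\begin{equation*}
	v:=2\cdot\mathbf 1_B-1,\qquad \ell:=\dist(B,\partial\Omega),\qquad A_*:=2\sqrt{W''(-1)}\,\ell=2\sqrt2\,\ell.
\end{equation*}
Our only assumption on the initial data is
\begin{equation}\label{data}
	\lim_{\e\to0}\|u_0^\e-v\|_{L^1}=0,\qquad \limsup_{\e\to0}P_\e[u_0^\e]\leq c_0|\partial B|.
\end{equation}
The question is how long the solution remains close to $v$.

\subsection{Metastability and the energy approach}
In one space dimension, Bronsard and Kohn \cite{BK} showed that slow motion follows from an accurate lower bound on the energy.
Bronsard and Hilhorst \cite{BH} adapted the argument to the Cahn--Hilliard equation, and Grant \cite{Grant} obtained exponentially small errors.
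Our starting point is the form given to it by Folino, Lattanzio and Mascia \cite{FLM} for the hyperbolic Cahn--Hilliard equation.
There the lower bound is proved, with error $e^{-A/\e}$, for all functions which are close to a step function in a \emph{weak} norm, the one controlled by the dissipation.
If the initial energy is exponentially close to this bound, almost nothing can be dissipated, and the solution needs an exponentially long time to leave the weak neighborhood.

If the initial excess of energy is not exponentially small, one must also show that it is spent before the layers have moved.
In one dimension this was done by Chen \cite{Chen} and by Otto and Reznikoff \cite{OR} for the Allen--Cahn equation, and by Scholtes and Westdickenberg \cite{SW} for the Cahn--Hilliard equation.
The idea of bounding the excess by the dissipation, which we also use, comes from \cite{OR}.

Less is known in higher dimensions.
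Alikakos and Fusco \cite{AF} constructed bubble solutions with exponentially small speed.
Alikakos, Bronsard and Fusco \cite{ABF} obtained slow motion by combining energy and spectral estimates.
The drift towards the boundary is studied in \cite{AFK} and, formally for a nonlocal Allen--Cahn equation, in \cite{Ward}, where the exponent $A_*$ already appears.
These results concern solutions which start on a manifold of bubbles, or in a neighborhood of it which shrinks with $\e$.
Murray and Rinaldi \cite{MR} and Leoni and Murray \cite{LM} applied the energy approach to mass-preserving flows in any dimension.
They assume an excess of order $\e$ and reach times which are algebraic in $1/\e$.
Related inequalities are the $\e$-uniform stability estimate of Maggi and Restrepo \cite{MaR} in the whole space and, for sharp interfaces, the quantitative Alexandrov theorem of \cite{JMPS}.
To our knowledge, it has remained open whether \eqref{data} alone implies exponentially slow motion when $d\geq2$.

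We prove that it does, and we identify the time scale.
Under \eqref{data},
\begin{equation}\label{main}
	\sup_{0\leq t\leq\exp(A/\e)}\|u^\e(\cdot,t)-v\|_{L^1}\xrightarrow[\e\to0]{}0
\end{equation}
for every $A<A_*$ (Theorem \ref{thm:slow}).
If a single point of $\partial\Omega$ is nearest to $B$, and somewhat more generally, \eqref{main} fails for every $A>A_*$ (Theorem \ref{thm:sharp}).
Both results come from Proposition \ref{prop:bounds}.
It gives a number $E_\e$, depending on the mass, such that
\begin{equation*}
	-Ce^{-A/\e}\leq P_\e[u]-E_\e\leq C\big(D[u]+e^{-A/\e}\big)
\end{equation*}
near $v$, where neither $C$ nor the size of the neighborhood depends on $\e$.
We treat only the quartic potential and a single bubble.
The restriction $d\leq3$ arises because the dissipation controls $\mu$ only in $H^1$.

In Section \ref{sec:reg} we show that a state with small dissipation and nearly optimal energy has a single interface, which is a graph of small slope over the sphere.
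That section follows ideas of Allard \cite{Allard}, Hutchinson and Tonegawa \cite{HT,Tonegawa} and Wang \cite{Wang}.
We include the proofs because we need a rough chemical potential and estimates up to the boundary.
Section \ref{sec:slow} contains the energy bounds and the two theorems.

\section{Almost stationary states}\label{sec:reg}
A sequence of pairs $(\e,u)$, with $\e\to0$, $u\in C^\infty(\overline\Omega)$ and $\partial_nu=0$ on $\partial\Omega$, is called \emph{admissible} if
\begin{equation}\label{adm}
	u\to v\ \mbox{ in }L^1,\qquad P_\e[u]\to c_0|\partial B|,\qquad D[u]\to0.
\end{equation}
We fix such a sequence throughout this section.
Constants do not depend on $\e$, statements are meant for small $\e$, and subsequences are not relabeled.
Set
\begin{gather*}
	e:=\frac\e2|\nabla u|^2+\frac{W(u)}\e,\qquad \xi:=\frac\e2|\nabla u|^2-\frac{W(u)}\e,\qquad T:=eI-\e\nabla u\otimes\nabla u,\\
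	s(u):=\frac{1-u^2}{\sqrt2},\qquad \Phi(u):=\int_{-1}^us,\qquad q(t):=\tanh\frac t{\sqrt2},\qquad \Gamma:=\{u=0\}.
\end{gather*}
Thus $s^2=2W$ and $q'=s(q)$.
We write $\bar\mu$ for the mean of $\mu$.
Since $\dv T=\mu\nabla u$ in $\Omega$ and $Tn=en$ on $\partial\Omega$, every smooth vector field $X$ satisfies
\begin{equation}\label{stress}
	\int_\Omega T:\nabla X=\int_\Omega(u+1)\dv(\mu X)+\int_{\partial\Omega}\big(e-(u+1)\mu\big)X\cdot n.
\end{equation}

\subsection{Basic estimates}
Parts (a) and (b) of the first lemma go back to \cite{LuM}.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] $e\,dx\rightharpoonup c_0\Hd|_{\partial B}$ on $\overline\Omega$, and $\|\xi\|_{L^1}\to0$.
\item[(b)] $\mu\to c_0(d-1)/(2R)$ in $H^1(\Omega)$.
\item[(c)] $|u|\leq1+C\sqrt\e$, and $w(y):=u(\e y)$ is bounded in $C^{1,1/2}(\overline\Omega/\e)$.
\item[(d)] $\int_{\partial\Omega}\big(e+|(u+1)\mu|\big)\to0$.
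\end{enumerate}
\end{lem}

\begin{proof}
(a) By Young's inequality, $e\geq|\nabla\Phi(u)|$.
Also $\Phi(u)\to c_0\mathbf 1_B$ in $L^1$.
Lower semicontinuity and \eqref{adm} give the convergence of $e$ and show that $\int(e-|\nabla\Phi(u)|)\to0$.
Finally, $\xi^2\leq2e(e-|\nabla\Phi(u)|)$.

(b) In \eqref{stress} take $X$ compactly supported, with $X=x$ near $\overline B$.
As $\operatorname{tr}T=(d-1)e-\xi$, we obtain $(d-1)c_0|\partial B|+o(1)=\bar\mu\,(2d|B|+o(1))$.

(c) In $\Omega/\e$ we have $-\Delta w+W'(w)=f:=\e\mu(\e\,\cdot)$, and $\|f\|_{L^6}\leq C\sqrt\e$ by (b).
Let $k$ solve $-\Delta k+2k=f$ with the Neumann condition.
Elliptic estimates in $\Omega/\e$ are uniform in $\e$, so
\begin{equation}\label{k}
	\|k\|_{C^{1,1/2}}\leq C\|k\|_{W^{2,6}}\leq C\|f\|_{L^6}\leq C\sqrt\e.
\end{equation}
The function $\tilde w:=w-k$ solves $\Delta\tilde w=W'(\tilde w+k)-2k$ with the Neumann condition.
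The maximum principle and the Schauder estimates give
\begin{equation}\label{wtilde}
	|\tilde w|\leq1+C\sqrt\e,\qquad \|\tilde w\|_{C^2}\leq C,\qquad |\Delta\tilde w-W'(\tilde w)|\leq C\sqrt\e.
\end{equation}

(d) Near $\partial\Omega$ we have $\Phi(u)\to0$ in $W^{1,1}$, and $\Phi(u)\geq c(u+1)^2$ by (c).
The trace theorem and (b) yield $\int_{\partial\Omega}|(u+1)\mu|\to0$.
Now use \eqref{stress} with $X$ supported near $\partial\Omega$ and equal to $n$ on it.
\end{proof}

Next we need a quantitative form of Modica's inequality \cite{Modica85}.
We obtain it from a two-point maximum principle, in the spirit of \cite{AX}.

\begin{lem}\label{lem:disc}
For every Lipschitz function $\chi\geq0$ on $\overline\Omega$,
\begin{equation*}
	\int_\Omega\chi\,\xi_+\leq C\int_\Omega\big(\e^{1/64}\chi+\e|\nabla\chi|\big)e+C\e\int_\Omega\chi\mu^2.
\end{equation*}
\end{lem}

\begin{proof}
We first show that
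\begin{equation}\label{modica}
	\e|\nabla u|\leq\sqrt{2W(u)}+C\e^{1/16}.
\end{equation}
Put $\kappa:=\e^{1/8}$ and let $g$ solve
\begin{equation*}
	g''+\kappa^2tg'=W'(g),\qquad g(0)=0,\qquad g'(0)=\sqrt{2W(0)+2\kappa}.
\end{equation*}
The quantity $H:=g'^2-2W(g)$ satisfies $H'=-2\kappa^2tg'^2$.
As long as $H\geq\kappa$ and $|g|\leq2$, we have $|t|\leq2\kappa^{-1/2}$ and hence $|H-2\kappa|\leq C\kappa^{3/2}$.
So $g$ maps an interval of length at most $4\kappa^{-1/2}$ increasingly onto $[-2,2]$, and there $\kappa\leq H\leq2\kappa$ and $|g''|\leq C$.
By \eqref{wtilde}, the function $\sigma:=g^{-1}(\tilde w)$ satisfies $\partial_n\sigma=0$ and
\begin{equation}\label{sigma}
	\Delta\sigma=\kappa^2\sigma+\frac{g''(\sigma)(1-|\nabla\sigma|^2)+O(\sqrt\e)}{g'(\sigma)}.
\end{equation}
Choose $\vartheta:\overline\Omega/\e\to[0,1]$, bounded in $C^2$, with $\partial_n\vartheta=1$.
Suppose that
\begin{equation*}
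	\Psi(x,y):=\sigma(x)-\sigma(y)-|x-y|-\sqrt\e\,\big(\vartheta(x)+\vartheta(y)\big)
\end{equation*}
has a maximum larger than $\kappa$ at $(x,y)$.
Then $0<|x-y|\leq4\kappa^{-1/2}$.
If $x$ were a boundary point, we would have $n(x)\cdot(x-y)\geq-C\e|x-y|^2$.
The outer normal derivative of $\Psi$ would then be at most $C\e\kappa^{-1/2}-\sqrt\e<0$, which is impossible.
The same holds for $y$.

Both points are therefore interior, and $|\nabla\sigma|^2=1+O(\sqrt\e)$ at both.
Translating them together gives $\Delta\sigma(x)-\Delta\sigma(y)\leq C\sqrt\e$.
Then \eqref{sigma} yields $\kappa^3\leq C\sqrt\e\,\kappa^{-1/2}$, which is false for small $\e$.
Hence $\sigma(x)-\sigma(y)\leq|x-y|+2\kappa$ for all $x,y$.

Let $G:=|\nabla\tilde w(y)|$ be larger than a suitable multiple of $\sqrt\kappa$.
Follow the gradient line of $\tilde w$ from $y$ for a length $\sqrt\kappa$.
It stays in $\overline\Omega/\e$, and by the $C^2$ bound it ends at a point $x$ with
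\begin{equation*}
	\sqrt\kappa\,(G-C\sqrt\kappa)\leq\tilde w(x)-\tilde w(y)\leq(\sqrt\kappa+2\kappa)\big(\sqrt{2W(\tilde w(y))}+C\sqrt\kappa\big).
\end{equation*}
Together with \eqref{k}, this proves \eqref{modica}.

Now let $\gamma:=\e^{1/64}$.
On $\{|u|\leq1-\gamma\}$, \eqref{modica} gives $\xi\leq C\gamma^2e$.
Let $\tau$ be the odd function equal to $-2\gamma u$ on $[0,\frac12]$ and to $\max\{u-1,-\gamma\}$ on $[\frac12,\infty)$.
Then $W'\tau\geq c\tau^2$ and $|\tau|\leq C\sqrt W$.
Multiplying the definition of $\mu$ by $\chi\tau(u)$ and integrating, we find
\begin{equation*}
	\int_{\{|u|>1-\gamma\}}\chi\e|\nabla u|^2\leq4\gamma\int\chi e+C\e\int|\nabla\chi|e+C\e\int\chi\mu^2.
\end{equation*}
This bounds $\xi_+$ on the remaining set.
\end{proof}

\subsection{Flatness of the interface}
Fix a smooth nonincreasing function $\chi_0\geq0$, supported in $[0,1)$, positive and constant on $[0,\frac12]$, with $c_0\int_{\R^{d-1}}\chi_0(|y|)\,dy=1$.
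For $x_0\in\overline\Omega$ put $\chi:=\chi_0(|x-x_0|/\rho)$ and
\begin{equation*}
	\Theta(x_0,\rho):=\rho^{1-d}\int_\Omega\chi e.
\end{equation*}
A \emph{blow-up} at a sequence of points $x_\e$ is a $C^1_{loc}$ limit of $u(x_\e+\e\,\cdot)$.
We shall use the following theorem of Wang \cite{Wang}: an entire solution of $\Delta w=W'(w)$ with $|w|\leq1$ and
\begin{equation}\label{wang}
	\lim_{K\to\infty}K^{1-d}\int_{B_K}\Big(\tfrac12|\nabla w|^2+W(w)\Big)\leq c_0|B_1^{d-1}|
\end{equation}
is one-dimensional.
Such a solution is $\pm1$ or a translate of $q(\nu\cdot y)$ with $|\nu|=1$.
The limit in \eqref{wang} exists by Modica's monotonicity formula \cite{Modica89}.

\begin{lem}\label{lem:mono}
\begin{enumerate}
\item[(a)] $\int_{B_\rho(x)\cap\Omega}e\leq C\rho^{d-1}$ for all $x\in\overline\Omega$ and $\rho\geq\e$.
\item[(b)] $u\to v$ uniformly on compact subsets of $\overline\Omega\setminus\partial B$.
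If $\dist(x_\e,\Gamma)/\e\to\infty$, then $W(u(x_\e))+\e|\nabla u(x_\e)|\to0$.
If $x_\e\in\Gamma$, every blow-up at $x_\e$ has the form $q(\nu\cdot y)$.
\item[(c)] If $x_\e\in\Gamma$ and $\e\ll\rho_\e\ll1$, then $\Theta(x_\e,\rho_\e)\to1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X=\chi\,(x-x_0)$, and let $\partial_r$ be the radial derivative about $x_0$.
A direct computation gives
\begin{equation*}
	\rho^d\,\partial_\rho\Theta=\int_\Omega\big(\rho\,\partial_\rho\chi\;\e|\partial_ru|^2+\chi\xi_-\big)-\int_\Omega\chi\xi_+-\int_\Omega T:\nabla X.
\end{equation*}
The first integral is nonnegative.
Denote by $\mathcal R$ its integral against $\rho^{-d}d\rho$ over $[\rho_1,\rho_2]$, where $\e\leq\rho_1<\rho_2\leq1$.

Since $\mu$ is bounded in $H^1\subset L^6$, both $\e\int\chi\mu^2$ and $\int(u+1)\dv(\mu X)$ are $O(\rho^{d-1/2})$.
The boundary term in \eqref{stress} vanishes if $B_{\rho_2}(x_0)\subset\Omega$.
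If $x_0\in\partial\Omega$, then $|X\cdot n|\leq C|x-x_0|^2\mathbf 1_{\{|x-x_0|<\rho\}}$ on $\partial\Omega$.
As $d\leq3$, the integral of this bound against $\rho^{-d}d\rho$ is bounded, so the boundary term contributes $o(1)$ by Lemma \ref{lem:basic}(d).
In either case Lemma \ref{lem:disc} yields
\begin{equation}\label{mono}
	\Theta(x_0,\rho_1)+\mathcal R\leq\Theta(x_0,\rho_2)+C\sqrt{\rho_2}+\Big(\frac{C\e}{\rho_1}+o(1)\Big)S+o(1),
\end{equation}
where $S$ is the supremum of $\rho^{1-d}\int_{B_\rho(x_0)\cap\Omega}e$ over $\rho_1\leq\rho\leq\rho_2$.

For $\rho_1\geq K\e$ with $K$ large, the term containing $S$ can be absorbed, because $\chi_0$ is positive on $[0,\frac12]$.
For an arbitrary center we apply this first up to the radius $\dist(x_0,\partial\Omega)$ and then about a nearest boundary point.
The result is that, for all $x_0\in\overline\Omega$ and $\e\leq\rho\leq\rho_2\leq\frac12$,
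\begin{equation}\label{upper}
	\rho^{1-d}\int_{B_\rho(x_0)\cap\Omega}e\leq C\rho_2^{1-d}\int_{B_{3\rho_2}(x_0)\cap\Omega}e+C\sqrt{\rho_2}+o(1).
\end{equation}
This proves (a).

Suppose $x_\e\to x_*\notin\partial B$.
Take $\rho=\e$ in \eqref{upper}, and let $\e\to0$ and then $\rho_2\to0$.
By Lemma \ref{lem:basic}(a),(c) we get $W(u(x_\e))+\e|\nabla u(x_\e)|\to0$.
Since $u\to v$ in $L^1$, the first claim in (b) follows.

Suppose $x_\e\to x_*\in\partial B$.
For fixed $\rho_2$ we have $\lim\Theta(x_\e,\rho_2)=1+O(\rho_2)$.
So \eqref{mono} and (a) give $\limsup\Theta(x_\e,K\e)\leq1+C/K$, and $\limsup\Theta(x_\e,\rho_\e)\leq1$ if $\e\ll\rho_\e\ll1$.
Every blow-up thus satisfies \eqref{wang}, and the rest of (b) follows from Wang's theorem.

Finally, if $x_\e\in\Gamma$, then $\Theta(x_\e,K\e)\to1$ as $\e\to0$ and then $K\to\infty$.
Using \eqref{mono} between $K\e$ and $\rho_\e$, we obtain (c).
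\end{proof}

We shall rescale about a point $x_\e$ by a factor $\rho\geq\e$.
The function $u(x_\e+\rho\,\cdot)$ has the parameter $\e':=\e/\rho$ and the chemical potential $\mu':=\rho\,\mu(x_\e+\rho\,\cdot)$, and
\begin{equation}\label{scalemu}
	\|\mu'\|_{L^6}+\|\nabla\mu'\|_{L^2}\leq C\sqrt\rho.
\end{equation}
We keep the letters $u,e,\xi,T,\Gamma$ for the rescaled objects.

\begin{lem}\label{lem:flat}
Let $x_\e\in\Gamma$ and $\e\leq\rho_\e\to0$, and rescale about $x_\e$ by $\rho_\e$.
Up to a subsequence and a rotation, one of the following holds, where $\Pi:=\{x_d=0\}$.
\begin{enumerate}
\item[(I)] $\e'\to\e_*>0$ and $u\to q(x_d/\e_*)$ in $C^1_{loc}$.
\item[(II)] $\e'\to0$, and both $e\,dx$ and $s(u)^2dx/\e'$ converge to $c_0\Hd|_\Pi$.
Moreover, $\Gamma\to\Pi$ locally in the Hausdorff distance, and $(u,\e'\nabla u)\to(\operatorname{sign}x_d,0)$ locally uniformly off $\Pi$.
\end{enumerate}
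\end{lem}

\begin{proof}
Case (I) is Lemma \ref{lem:mono}(b), so let $\e'\to0$.
We may assume that $e\,dx\rightharpoonup\mathfrak m$ and that $\Gamma$ converges to a closed set $\Gamma_\infty\ni0$.
Off $\Gamma_\infty$ we have $|u|\to1$ and $\e'\nabla u\to0$ locally uniformly.
If $\pm u\geq\frac34$ on the support of a cut-off function $\psi$, testing with $\psi^2(u\mp1)$ gives
\begin{equation*}
	\int\psi^2e\leq C\e'^2\int|\nabla\psi|^2e+C\e'\int\psi^2\mu'^2\to0.
\end{equation*}
Hence $\mathfrak m$ is supported in $\Gamma_\infty$.

By Lemma \ref{lem:mono}(c), $\mathcal R\to0$ in \eqref{mono} whenever the center lies on $\Gamma$ and both radii are comparable to $\rho_\e$.
In view of Lemmas \ref{lem:disc} and \ref{lem:mono}(a), it follows that in $L^1_{loc}$
\begin{equation*}
	\xi\to0,\qquad \e'\big((x-y)\cdot\nabla u\big)^2\to0\quad\mbox{for every }y\in\Gamma_\infty.
\end{equation*}
Therefore $\e'(y\cdot\nabla u)^2\to0$ for every $y$ in the linear span of $\Gamma_\infty$.
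Since $\mathfrak m\neq0$, this span is not $\R^d$.
Since $\mathfrak m(B_r(y))\leq Cr^{d-1}$, it is a hyperplane, say $\Pi$.
Thus $T\rightharpoonup(I-\mathbf e_d\otimes\mathbf e_d)\mathfrak m$, and this limit is divergence free by \eqref{scalemu}.
So $\mathfrak m$ is a multiple of $\Hd|_\Pi$.
By Lemma \ref{lem:mono}(c) the multiple is $c_0$, and in particular $\Gamma_\infty=\Pi$.

It remains to see that $u$ has opposite signs on the two sides of $\Pi$.
Return to the original variables.
What we have proved applies to any sequence of radii in $[\e,\rho_\e]$.
Hence the fraction of $B_r(x_\e)$ on which $u>0$ is within $o(1)$ of $\{0,\frac12,1\}$, uniformly for $r\in[\e,\rho_\e]$.
This fraction is continuous in $r$ and tends to $\frac12$ for $r=\e$.
It therefore tends to $\frac12$ for $r=\rho_\e$.
\end{proof}

\subsection{Direction of the interface}
We measure flatness by the defect in Young's inequality.
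For a unit vector $\nu$ let
\begin{equation}\label{defect}
	b_\nu:=\sqrt\e\,\nabla u-\frac{s(u)}{\sqrt\e}\,\nu,\qquad\mbox{so that}\qquad \tfrac12|b_\nu|^2=e-\nu\cdot\nabla\Phi(u).
\end{equation}
For $x\in\Gamma$ define
\begin{equation*}
	\X(x,\rho)^2:=\min_{|\nu|=1}\rho^{1-d}\int_{B_\rho(x)}|b_\nu|^2,
\end{equation*}
and let $\nu(x,\rho)$ be a minimizer.
Lemma \ref{lem:flat} and \eqref{defect} show that $\X(x_\e,\rho_\e)\to0$ whenever $x_\e\in\Gamma$ and $\e\leq\rho_\e\to0$.
The lemma also provides $\rho_0,c>0$ such that $\int_{B_\rho(x)}s(u)^2/\e\geq c\rho^{d-1}$ for $x\in\Gamma$ and $\e\leq\rho\leq\rho_0$.
Consequently, if $x,x'\in\Gamma$, $B_\rho(x)\subset B_{\rho'}(x')$ and $\e\leq\rho\leq\rho'\leq\min\{8\rho,\rho_0\}$, then
\begin{equation}\label{turn}
	|\nu(x,\rho)-\nu(x',\rho')|\leq C\big(\X(x,\rho)+\X(x',\rho')\big).
\end{equation}

\begin{prop}\label{prop:holder}
For $x\in\Gamma$ and $\e\leq\rho\leq\rho_0$ we have $\X(x,\rho)\leq C\rho^{1/4}$.
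\end{prop}

\begin{proof}
We argue by scaling, as in \cite{Simon}.
Suppose that the maximum of $\rho^{-1/4}\X(x,\rho)$ tends to infinity, and let it be attained at $(x_\e,\rho_\e)$.
Since $\X$ is bounded, $\rho_\e\to0$.
Hence $\delta:=\X(x_\e,\rho_\e)\to0$, while $\sqrt{\rho_\e}=o(\delta)$.

Rescale about $x_\e$ by $\rho_\e$ and rotate so that $\nu(0,1)=\mathbf e_d$.
Lemma \ref{lem:flat} then applies without a further rotation.
In the new variables $\X(y,r)\leq\delta r^{1/4}$, and the norms in \eqref{scalemu} are $o(\delta)$.
Write $b:=b_{\mathbf e_d}$ and $a:=s(u)/\sqrt{\e'}$.
Summing \eqref{turn} over dyadic scales, we find for each fixed $L\geq1$
\begin{equation}\label{growth}
	\int_{B_L}|b|^2\leq C\delta^2L^{d-1/2},
\end{equation}
and $|\nu(y,r)-\mathbf e_d|\leq C\delta$ for $y\in\Gamma\cap B_2$ and $\e'\leq r\leq1$.

We use two identities.
The first is $T\mathbf e_d=-ab-b_db+\frac12|b|^2\mathbf e_d$, where $b_d=b\cdot\mathbf e_d$.
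Since $\dv(T\mathbf e_d)=\partial_d(\mu'u)-u\,\partial_d\mu'$, it implies
\begin{equation}\label{divfree}
	\dv(ab/\delta)\to0\quad\mbox{in the sense of distributions.}
\end{equation}
The second is obtained by differentiating the equation and using $W''=s'^2+ss''$:
\begin{equation}\label{beq}
	-\e'^2\Delta b_\nu+W''(u)b_\nu=s''\,\big(b_\nu\cdot(\e'\nabla u+s(u)\nu)\big)\nu+\e'^{3/2}\nabla\mu'-\e'^{1/2}s'(u)\mu'\nu.
\end{equation}
Its last two terms are $o(\delta)$ in $L^2_{loc}$.
In each case of Lemma \ref{lem:flat} we shall find unit vectors $\nu_*$ with $\|b_{\nu_*}\|_{L^2(B_1)}=o(\delta)$.
This contradicts $\X(0,1)=\delta$.
Below, a prime on a vector or on $\nabla$ denotes the first $d-1$ components.

\emph{Case (I).}
By \eqref{growth} and \eqref{beq}, $b/\delta$ is bounded in $H^1_{loc}$, so it converges in $L^2_{loc}$.
On compact sets $|u|$ stays away from $1$, and $b/\delta=a\nabla\big((\e'q^{-1}(u)-x_d)/\delta\big)$.
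The limit is therefore $a_*\nabla\psi$ for some function $\psi$, where $a_*:=q'(x_d/\e_*)/\sqrt{\e_*}$.
By \eqref{divfree} and \eqref{growth},
\begin{equation*}
	\dv(a_*^2\nabla\psi)=0,\qquad \int_{B_L}a_*^2|\nabla\psi|^2\leq CL^{d-1/2}.
\end{equation*}
For $i,j<d$, the functions $\partial_i\psi$ and $\partial_{ij}\psi$ solve the same equation.
Two applications of Caccioppoli's inequality give $\int_{B_L}a_*^2|\nabla\partial_{ij}\psi|^2\leq CL^{d-9/2}\to0$.
So $\partial_{ij}\psi$ is constant, and it is zero by the growth bound.
Thus $\psi=\sum_{i<d}p_i(x_d)x_i+p_0(x_d)$, and each $a_*^2\,dp_i/dx_d$ is constant.
As $a_*^{-2}$ grows exponentially, all the $p_i$ are constant.
We take for $\nu_*$ the unit vector near $\mathbf e_d$ with $\nu_*'=\delta(p_1,\dots,p_{d-1})$.

\emph{Case (II).}
By \eqref{growth} and the Cauchy--Schwarz inequality, $ab/\delta$ converges to a measure $c_0\,p\,\Hd|_\Pi$ with $\int_{\Pi\cap B_L}|p|^2\leq CL^{d-1/2}$.
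Since $ab'=\nabla'\Phi(u)$, the field $p'$ is curl free on $\Pi$.
By \eqref{divfree} it is divergence free on $\Pi$.
It is thus harmonic with sublinear growth, hence constant.
Let $\nu_*$ be the unit vector near $\mathbf e_d$ with $\nu_*'=\delta p'$.

Fix a small $r>0$ and let $y\in\Gamma\cap B_2$.
Test the identity $ab=ab_{\nu(y,r)}+a^2(\nu(y,r)-\mathbf e_d)$ with a cut-off function of $B_r(y)$.
This gives $|\nu(y,r)-\nu_*|\leq C\delta(r^{1/4}+o(1))$, and so
\begin{equation*}
	\int_{B_r(y)}|b_{\nu_*}|^2\leq C\delta^2r^{d-1}(r^{1/2}+o(1)).
\end{equation*}
The set $B_1\cap\{|x_d|\leq r/2\}$ is covered by $Cr^{1-d}$ such balls.

On $B_2\cap\{|x_d|\geq r/4\}$ we have $W''(u)\to2$ and $\e'\nabla u+s(u)\nu_*\to0$ uniformly.
We test \eqref{beq} with $b_{\nu_*}$ times the square of a cut-off function, and find
\begin{equation*}
	\int_{B_1\cap\{|x_d|\geq r/2\}}|b_{\nu_*}|^2\leq C\frac{\e'^2}{r^2}\int_{B_2}|b_{\nu_*}|^2+o(\delta^2)=o(\delta^2).
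\end{equation*}
Since $r$ is arbitrary, $\|b_{\nu_*}\|_{L^2(B_1)}=o(\delta)$.
\end{proof}

\begin{prop}\label{prop:graph}
Let $z_\e\to0$, and let $(r,\theta)$ be polar coordinates about $z_\e$.
Then $\Gamma$ is a graph $\{r=R_\Gamma(\theta)\}$ with $R_\Gamma\to R$ uniformly.
With $t:=(R_\Gamma(\theta)-r)/\e$, we have
\begin{equation}\label{profile}
	\sup_\Omega\big(|u-q(t)|+|\e\nabla u+q'(t)\theta|\big)\to0.
\end{equation}
\end{prop}

\begin{proof}
Let $x_\e\in\Gamma$ tend to $x_*\in\partial B$.
By \eqref{defect} and Lemma \ref{lem:basic}(a),
\begin{equation*}
	\tfrac12|b_\nu|^2dx\rightharpoonup c_0(1+\nu\cdot x/R)\,\Hd|_{\partial B}.
\end{equation*}
For fixed small $\rho$, Proposition \ref{prop:holder} thus gives $\limsup|\nu(x_\e,\rho)+x_*/R|\leq C\rho^{1/4}$.
Together with \eqref{turn}, it also gives $|\nu(x_\e,\e)-\nu(x_\e,\rho)|\leq C\rho^{1/4}$.
Hence $\nu(x_\e,\e)\to-x_*/R$, and the blow-up at $x_\e$ is $q(-x_*\cdot y/R)$.

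In particular $\partial_ru<0$ on $\Gamma$, so each ray meets $\Gamma$ exactly once.
The same blow-up proves \eqref{profile} at points within distance $O(\e)$ of $\Gamma$.
At the other points, \eqref{profile} follows from Lemma \ref{lem:mono}(b).
\end{proof}

\section{Slow motion}\label{sec:slow}
Unless stated otherwise, we fix $A\in(0,A_*)$ and write $\omega:=e^{-A/2\e}$.

\subsection{Construction of a reference bubble}
We begin with the well-known local minimality of the ball.

\begin{lem}\label{lem:ball}
If $F\subset\Omega$ has the volume of $B$ and $|F\triangle B|$ is small enough, then $\Per(F;\Omega)\geq|\partial B|$.
Equality holds only if $F$ is a ball.
\end{lem}

\begin{proof}
Let $m(t):=|F\setminus B_t|$.
Apply the isoperimetric inequality to $F\cap B_t$, and the relative one in $\Omega\setminus\overline B_t$.
For almost every $t\in(R,R+\ell/2)$ we get
\begin{equation*}
	\Per(F;\Omega)\geq|\partial B|-Cm(t)-|m'(t)|+2c\,m(t)^{1-1/d}.
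\end{equation*}
If $m(R)$ is small, then $|m'|\leq c\,m^{1-1/d}$ on a set of positive measure.
Indeed, otherwise $m^{1/d}$ would be positive on the whole interval and decrease at a rate at least $c/d$.
For such $t$ we obtain $\Per(F;\Omega)\geq|\partial B|+\frac c2m(t)^{1-1/d}$.
In the case of equality $m(t)=0$, and so $F$ is a ball.
\end{proof}

If $|\tilde v|=1$, then $\|\tilde v-v\|_{L^1}=\int v(v-\tilde v)$, which is small when $\|\tilde v-v\|_{-1}$ is small.
Lemma \ref{lem:ball} and the Modica--Mortola theorem therefore give $\delta_0>0$ such that, as $\e\to0$,
\begin{equation}\label{crude}
	\|u-v\|_{-1}\leq\delta_0\ \mbox{ and }\ \int_\Omega(u-v)\to0\quad\Longrightarrow\quad\liminf P_\e[u]\geq c_0|\partial B|.
\end{equation}

Let $\Omega^*=B_{R^*}(0)$ be the ball with $|\Omega^*|=|\Omega|$.
Note that $R^*\geq R+\ell$.
For $\e$ small and $M$ close to $\int_\Omega v$, choose a minimizer $U$ of the energy on $\Omega^*$ among the radial functions of mass $M$ in a fixed small closed $L^1$-ball about $v$.
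All limits in the rest of this subsection are taken as $\e\to0$ and $M\to\int_\Omega v$.

By Lemma \ref{lem:ball} and the argument of Kohn and Sternberg \cite{KS}, $U\to v$ in $L^1$ and the energy of $U$ tends to $c_0|\partial B|$.
The $L^1$ constraint is thus inactive, so $\mu[U]$ is a constant $\lambda$ and $U$ is admissible in $\Omega^*$.
By Section \ref{sec:reg},
\begin{equation}\label{lambda}
	\lambda\to c_0(d-1)/(2R),
\end{equation}
and $U$ satisfies \eqref{profile} with a constant radius $R_\e\to R$.
Set $\phi_\e(r):=q'((R_\e-r)/\e)$.
Since $\int q'^2=c_0$, it follows from \eqref{profile} and Lemma \ref{lem:basic}(a) that
\begin{equation}\label{Uprime}
	\sqrt\e\,\big(U'+\phi_\e/\e\big)\to0\quad\mbox{in }L^2(R/2,R+\ell/2).
\end{equation}

Choose $\gamma<\sqrt2$ and $\eta\in(0,\ell/4)$ with $\gamma(\ell-4\eta)>A/2$.
Let $\beta$ be the root of $W'(\beta)=\e\lambda$ near $-1$.
For $r\geq R+\eta$ we have $\e^2\Delta(U-\beta)=(2+o(1))(U-\beta)$.
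The maximum principle gives
\begin{equation*}
	|U-\beta|\leq e^{-\gamma(r-R-\eta)/\e}+e^{-\gamma(2R^*-r-R-\eta)/\e}.
\end{equation*}
Hence $U-\beta$ and its first two derivatives are $O(\e^2\omega)$ for $r\geq R+\ell-2\eta$.

Let $\chi$ be a radial cut-off function, equal to $1$ for $r\leq R+\ell-2\eta$ and to $0$ for $r\geq R+\ell-\eta$.
Define
\begin{equation*}
	V:=\chi U+(1-\chi)\beta_1\quad\mbox{on }\R^d,
\end{equation*}
where the constant $\beta_1=\beta+O(\e^2\omega)$ is chosen so that $\int_{\Omega^*}V=M$.
Then
\begin{equation}\label{residual}
	|\mu[V]-\lambda|\leq\omega,\qquad V=U\ \mbox{ for }r\leq R+\ell/2.
\end{equation}
For $|z|<\eta$, the function $V(\cdot-z)$ is constant near $\partial\Omega$.
Since $|\Omega|=|\Omega^*|$, it has mass $M$ in $\Omega$, and its energy
\begin{equation*}
	E_\e(M):=P_\e[V(\cdot-z)]
\end{equation*}
does not depend on $z$.
Clearly $E_\e(M)\to c_0|\partial B|$.

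\subsection{Energy bounds}
We first treat admissible sequences.
The proof is a diffuse counterpart of Fuglede's expansion of the perimeter near a sphere \cite{Fuglede}.

\begin{lem}\label{lem:convex}
For every admissible sequence there is $C>0$ such that, for small $\e$,
\begin{equation*}
	-C\omega^2\leq P_\e[u]-E_\e(M)\leq C\big(D[u]+\omega^2\big),\qquad M:=\int_\Omega u.
\end{equation*}
\end{lem}

\begin{proof}
\emph{Step 1: coordinates.}
Let $z:=(M-\beta_1|\Omega|)^{-1}\int_\Omega x(u-\beta_1)$.
Then $z\to0$.
We move the origin to $z$ and write $x=r\theta$ with $\theta\in\mathbb S:=\mathbb S^{d-1}$.
By the choice of $M$ and $z$,
\begin{equation}\label{moments}
	\int_\Omega l\,(u-V)=0\quad\mbox{for every affine function }l.
\end{equation}
Fix $\zeta\in C_c^\infty((R/2,R+\ell/2))$, equal to $1$ on a closed interval $J$ centered at $R$.
We look for $h:\mathbb S\to\R$ such that $\varphi(x):=u(x+\zeta(r)h(\theta)\theta)-V(x)$ satisfies
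\begin{equation}\label{orth}
	\int_J\varphi(r\theta)\,\phi_\e(r)\,dr=0\quad\mbox{for every }\theta.
\end{equation}
Put $h=R_\Gamma-R_\e+\e\alpha$.
By \eqref{profile}, the left-hand side of \eqref{orth} divided by $\e$ converges to $\int_\R(q(t-\alpha)-q(t))q'(t)\,dt$.
The convergence is in $C^1_{loc}$ as a function of $\alpha$, uniformly in $\theta$.
The limit has a simple zero at $\alpha=0$.
So the implicit function theorem gives a smooth solution $h$ with $\alpha\to0$ uniformly.
Differentiating \eqref{orth} in $\theta$ and using \eqref{profile} again, we find $\nabla h\to0$ uniformly.
Thus
\begin{equation}\label{small}
	\|h\|_{C^1(\mathbb S)}+\|\varphi\|_{L^\infty}\to0.
\end{equation}
Define
\begin{equation*}
	N^2:=\|h\|_{H^1(\mathbb S)}^2+\int_\Omega\Big(\e|\nabla\varphi|^2+\frac{\varphi^2}\e\Big).
\end{equation*}

\emph{Step 2: a path from $V$ to $u$.}
For $t\in[0,1]$, the map $Y_t(x):=x+t\zeta h\theta$ is a diffeomorphism of $\Omega$.
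Let $u^t:=(V+t\varphi)\circ Y_t^{-1}$, so that $u^0=V$ and $u^1=u$, and let
\begin{equation*}
	F(t):=P_\e[u^t]-\lambda\int_\Omega u^t.
\end{equation*}
With $H:=\nabla(\zeta h\theta)$, a change of variables shows that $F(t)$ equals
\begin{equation*}
	\int_\Omega\Big[\frac\e2\big|(I+tH)^{-\top}\nabla(V+t\varphi)\big|^2+\frac{W(V+t\varphi)}\e-\lambda(V+t\varphi)\Big]\det(I+tH).
\end{equation*}
We have $|H|\leq C(|h|+|\nabla h|)$ and $|W'(V)|\leq C\sqrt{W(V)}$.
The third $t$-derivative of the integrand is therefore at most
\begin{equation*}
	C\big(|H|+|\varphi|\big)\Big[|H|^2\Big(1+\e V'^2+\frac{W(V)}\e\Big)+\e|\nabla\varphi|^2+\frac{\varphi^2}\e\Big].
\end{equation*}
The energy of $V$ along a ray is bounded on the support of $\zeta$.
So \eqref{small} gives $F'''=o(N^2)$ on $[0,1]$.

At $t=0$ we have $\partial_tu^t=\varphi-kV'$, where $k:=\zeta h$.
Also $\partial_t^2u^t$ is supported in the support of $\zeta$, where $\mu[V]=\lambda$.
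By \eqref{residual},
\begin{equation}\label{Fzero}
	|F'(0)|\leq C\omega N,\qquad F''(0)=Q(\varphi-kV'),
\end{equation}
where $Q(g):=\int_\Omega\big(\e|\nabla g|^2+\e^{-1}W''(V)g^2\big)$.

Similarly, for affine $l$ let $m_l(t):=\int_\Omega l\,u^t$.
The same change of variables gives
\begin{equation*}
	|m_l''|\leq C\int_\Omega|H|\big(|H|+|\varphi|\big),
\end{equation*}
which is both $O(N^2)$ and $o(N)$.
Since $m_l(0)=m_l(1)$ by \eqref{moments}, we get
\begin{equation}\label{mprime}
	m_l'(0)=o(N),\qquad m_l'(1)=O(N^2).
\end{equation}

\emph{Step 3: $F''(0)\geq cN^2$.}
Write $Q(\cdot,\cdot)$ for the bilinear form of $Q$.
On the support of $\zeta$,
\begin{equation*}
	-\e\Delta V'+\e^{-1}W''(V)V'=-\e(d-1)r^{-2}V'.
\end{equation*}
Using \eqref{Uprime}, we obtain
\begin{align*}
	Q(kV')&=\int_\Omega\e V'^2\Big(|\nabla k|^2-\frac{d-1}{r^2}k^2\Big)\\
	&=c_0R^{d-3}\int_{\mathbb S}\big(|\nabla h|^2-(d-1)h^2\big)+o(N^2).
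\end{align*}
Moreover,
\begin{equation*}
	m_l'(0)=\int_\Omega l\,(\varphi-kV')=2R^{d-1}\int_{\mathbb S}l(R\theta)h+o(N).
\end{equation*}
By \eqref{mprime}, the components of $h$ along the spherical harmonics of degrees $0$ and $1$ are $o(N)$.
The other eigenvalues of $-\Delta_{\mathbb S}$ are at least $2d$.
Hence
\begin{equation}\label{Qh}
	Q(kV')\geq c\|h\|_{H^1}^2-o(N^2).
\end{equation}

The mixed term is
\begin{equation*}
	Q(\varphi,kV')=-\int_\Omega\e\frac{d-1}{r^2}k\varphi V'+\int_\Omega\e\big(V'\nabla\varphi-\varphi\nabla V'\big)\cdot\nabla k.
\end{equation*}
The first integral is $O(\e N^2)$.
In the second, the radial part of $\nabla k$ is supported where $\zeta'\neq0$.
There $\int(\e V'^2+\e^3V''^2)\,dr\to0$, by Lemma \ref{lem:basic}(a) and the equation for $U$, so this part is $o(N^2)$.
The tangential part is
\begin{equation*}
	\int_{\mathbb S}\nabla h\cdot\int\e\,\zeta r^{d-3}V'\,\nabla_\theta\varphi\,dr.
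\end{equation*}
By \eqref{Uprime} we may replace $\e\zeta r^{d-3}V'$ by $-R^{d-3}\phi_\e\mathbf 1_J$, with an error $o(N^2)$.
The resulting expression vanishes, as we see by differentiating \eqref{orth}.
Thus $Q(\varphi,kV')=o(N^2)$.

Finally, the operator $-\partial^2+W''(q)$ on $\R$ is nonnegative, its kernel is spanned by $q'$, and it has a spectral gap.
So for some $c,C>0$ and all $g\in H^1(\R)$,
\begin{equation*}
	\int\big(g'^2+W''(q)g^2\big)\geq c\int g^2-C\Big(\int gq'\Big)^2.
\end{equation*}
Fix $K$ large, and split $\varphi$ with a quadratic partition of unity at distance $K\e$ from the sphere $r=R_\e$.
This costs at most $CK^{-2}\int\varphi^2/\e$.
On the outer piece $W''(V)\geq1$.
On the inner piece, $W''(V)=W''(q)+o(1)$ and $r=R+o(1)$, so the last inequality applies along each ray.
By \eqref{orth} and the decay of $q'$, its negative term contributes at most $o_K(1)\int\varphi^2/\e$, where $o_K(1)\to0$ as $K\to\infty$.
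Hence $Q(\varphi)\geq c\int\varphi^2/\e$.
Since $W''\geq-1$, this implies $Q(\varphi)\geq c\int(\e|\nabla\varphi|^2+\varphi^2/\e)$.
Together with \eqref{Qh}, we conclude that $F''(0)\geq cN^2$.

\emph{Step 4: conclusion.}
By Steps 2 and 3, $F''\geq cN^2$ on $[0,1]$.
Also $F(1)-F(0)=P_\e[u]-E_\e(M)$.
From \eqref{Fzero} we get
\begin{equation}\label{chain}
	\tfrac c2N^2-C\omega N\leq P_\e[u]-E_\e(M)\leq F'(1).
\end{equation}
The left-hand side is at least $-C\omega^2$, which is the lower bound.

Let $\dot u:=\partial_tu^t|_{t=1}=\varphi\circ Y_1^{-1}-(\zeta\circ Y_1^{-1})\,h\,\partial_ru$.
Then
\begin{equation*}
	F'(1)=\int_\Omega(\mu-\bar\mu)\,\dot u+(\bar\mu-\lambda)\int_\Omega\dot u.
\end{equation*}
The last term is $o(N^2)$ by \eqref{mprime}, \eqref{lambda} and Lemma \ref{lem:basic}(b).
In the first term we integrate the factor $\partial_ru$ by parts along the rays.
Since $u$ is bounded, Poincar\'e's inequality bounds this term by $CND[u]^{1/2}$.
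Now \eqref{chain} gives $N\leq C(D[u]^{1/2}+\omega)$, and then the upper bound.
\end{proof}

The next proposition is the multi-dimensional version of the lower bound of \cite{FLM}, together with its converse.

\begin{prop}\label{prop:bounds}
Let $A\in(0,A_*)$.
There are $\delta,C>0$, depending only on $\Omega$, $B$ and $A$, with the following property.
If $\e\leq\delta$, $u\in H^1(\Omega)$, $\|u-v\|_{-1}\leq\delta$ and $M=\int_\Omega u$, then
\begin{equation}\label{lower}
	P_\e[u]\geq E_\e(M)-Ce^{-A/\e}.
\end{equation}
If in addition $u$ is smooth, $\partial_nu=0$ and $P_\e[u]\leq c_0|\partial B|+\delta$, then
\begin{equation}\label{PL}
	P_\e[u]\leq E_\e(M)+C\big(D[u]+e^{-A/\e}\big).
\end{equation}
\end{prop}

\begin{proof}
Suppose that one of the inequalities fails for $\delta=1/j$ and $C=j$, for infinitely many $j$.
The corresponding functions converge to $v$ in the weak norm and satisfy $\limsup P_\e[u]\leq c_0|\partial B|$.
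By the Modica--Mortola theorem, $u\to v$ in $L^1$ and $P_\e[u]\to c_0|\partial B|$.

If \eqref{PL} fails, then $D[u]\leq(P_\e[u]-E_\e(M))/j\to0$.
The sequence is thus admissible, and it contradicts Lemma \ref{lem:convex}.

If \eqref{lower} fails, solve \eqref{CH} with initial datum $u$.
By \eqref{crude}, the solution dissipates only $o(1)$ while it remains within weak distance $\delta_0$ of $v$.
By \eqref{diss}, it then moves by $o(1)$ in the weak norm during the time interval $[0,1]$.
At some time in $(0,1)$ its dissipation is $o(1)$.
This produces an admissible sequence with the same masses and no larger energies, again contradicting Lemma \ref{lem:convex}.
\end{proof}

\subsection{Persistence of the bubble}
We can now prove the first main result.

\begin{thm}\label{thm:slow}
Let $d\in\{2,3\}$, and let $u^\e$ solve \eqref{CH}--\eqref{BC} with initial data satisfying \eqref{data}.
Then, for every $A<2\sqrt2\,\dist(B,\partial\Omega)$,
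\begin{equation*}
	\sup_{0\leq t\leq\exp(A/\e)}\|u^\e(\cdot,t)-v\|_{L^1}\xrightarrow[\e\to0]{}0.
\end{equation*}
\end{thm}

\begin{proof}
We may assume $A>0$.
Take $A_1\in(A,A_*)$, apply Proposition \ref{prop:bounds} with $A_1$, and put $\omega_1:=e^{-A_1/2\e}$.
Let $T_\e\in(0,\infty]$ be the first time at which $\|u^\e-v\|_{-1}=\delta$.
Define
\begin{equation*}
	G(t):=P_\e[u^\e(t)]-E_\e(M)+C\omega_1^2,\qquad M=\int_\Omega u_0^\e.
\end{equation*}
For $0<t<T_\e$, \eqref{diss}, \eqref{lower} and \eqref{PL} give
\begin{equation*}
	G'=-D,\qquad 0\leq G\leq C_1(D+\omega_1^2).
\end{equation*}
Moreover $G(0)\to0$ by \eqref{data}.
In particular,
\begin{equation}\label{relax}
	0\leq G(t)\leq G(0)e^{-t/C_1}+C_1\omega_1^2\qquad\mbox{for }t<T_\e.
\end{equation}
As long as $G\geq2C_1\omega_1^2$, we have $D\geq G/(2C_1)$, and so $\sqrt D\leq-C(\sqrt G)'$.
During this first stage $\int\sqrt D\,dt\leq C\sqrt{G(0)}$.
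Afterwards, at most $2C_1\omega_1^2$ can be dissipated before time $T_\e$.
By \eqref{diss} and the Cauchy--Schwarz inequality,
\begin{equation*}
	\|u^\e(t)-u_0^\e\|_{-1}\leq C\sqrt{G(0)}+C\omega_1\sqrt t\qquad\mbox{for }t<T_\e.
\end{equation*}
The right-hand side tends to zero uniformly for $t\leq e^{A/\e}$.
Hence $T_\e>e^{A/\e}$ for small $\e$, and $u^\e(t)\to v$ in the weak norm, uniformly on this interval.
Since the energies are bounded, compactness gives the convergence in $L^1$.
\end{proof}

\begin{rem}
Theorem \ref{thm:slow} can be restated without sequences.
Given $A<A_*$ and $\eta>0$, there is $\delta>0$ with the following property.
If $\e$, $\|u_0-v\|_{L^1}$ and $P_\e[u_0]-c_0|\partial B|$ are all less than $\delta$, then $\|u(t)-v\|_{L^1}<\eta$ up to time $e^{A/\e}$.
The metastable neighborhood of the ball thus has a size independent of $\e$.
\end{rem}

\subsection{Optimality of the time scale}
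Some geometric condition is needed for the bubble to move, since a concentric bubble in a ball can be stationary.
We assume that
\begin{equation}\label{geom}
	\mbox{there is a unit vector $\nu$ with $\nu\cdot n>0$ on }\partial\Omega\cap\partial B_{R+\ell}.
\end{equation}
This holds if only one point of $\partial\Omega$ is nearest to $B$, hence for almost every position of the center.
Under \eqref{geom} the boundary exerts a net force on the bubble, and this force bounds the dissipation from below.

\begin{prop}\label{prop:force}
Assume \eqref{geom}.
Every admissible sequence satisfies
\begin{equation*}
	\liminf_{\e\to0}\,\e\log D[u]\geq-2A_*.
\end{equation*}
\end{prop}

\begin{proof}
Suppose that $\sqrt D\leq e^{-A/\e}$ along a subsequence, with $A>A_*$.
Let $\beta$ be the root of $W'(\beta)=\e\bar\mu$ near $-1$.
Set $g:=u-\beta$ and
\begin{equation*}
	\pi:=\frac\e2|\nabla u|^2+\frac{W(u)-W(\beta)-W'(\beta)g}\e.
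\end{equation*}
On $\partial\Omega$ we have $u\to-1$ uniformly, so $\pi$ is comparable to $\e|\nabla g|^2+g^2/\e$ there.
Since $\dv T=\mu\nabla u$ and $\int_{\partial\Omega}n=0$,
\begin{equation}\label{force}
	\int_{\partial\Omega}\pi\,\nu\cdot n=\int_\Omega(\mu-\bar\mu)\,\nu\cdot\nabla u=O(\sqrt D).
\end{equation}
The last equality follows by an integration by parts.

By \eqref{geom}, there is $\eta_0\in(0,\ell)$ such that $x\cdot n>0$ and $\nu\cdot n\geq c>0$ on $\partial\Omega\cap B_{R+\ell+\eta_0}$.
Let $\eta>0$ be small and let $\gamma_-<\sqrt2<\gamma_+$ be close to $\sqrt2$.
The function $g$ solves
\begin{equation*}
	-\e^2\Delta g+\Lambda g=\e(\mu-\bar\mu),\qquad \Lambda:=u^2+u\beta+\beta^2-1.
\end{equation*}
On $\Omega':=\{u<-3/4\}$ we have $1\leq\Lambda\leq2+o(1)$.
By Lemma \ref{lem:mono}(b), $\Omega'$ contains $\Omega\setminus B_{R+\eta/2}$, where $\Lambda\to2$ uniformly, and it is disjoint from $B_{R-\eta}$.

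\emph{Upper bound for the tail.}
Let $a(x):=\gamma_-\min\{(|x|-R-\eta)_+,\ \ell+\eta_0-\eta\}$, so that $a\leq A_*$.
Let $\chi$ be a cut-off function, equal to $0$ on $B_{R+\eta/2}$ and to $1$ outside $B_{R+\eta}$.
Testing the equation with $\chi^2e^{2a/\e}g$ gives $\int\chi^2e^{2a/\e}g^2\leq C$.
By elliptic estimates on balls of radius $\e$,
\begin{equation}\label{tailup}
	\pi\leq\e^{-C}e^{-2\gamma_-(\ell+\eta_0-\eta)/\e}+\e^{-C}D\qquad\mbox{on }\partial\Omega\setminus B_{R+\ell+\eta_0}.
\end{equation}

\emph{Lower bound for the tail.}
Let $k$ solve $-\e^2\Delta k+2k=\e(\mu-\bar\mu)$ with the Neumann condition.
As in \eqref{k}, $|k|\leq C\sqrt D$.
For $C$ large, $\hat g:=g-k+C\sqrt D$ satisfies $-\e^2\Delta\hat g+\Lambda\hat g\geq0$ in $\Omega'$.
Also $\partial_n\hat g=0$ on $\partial\Omega$, and $\hat g\geq\frac15$ on $\Omega\cap\partial\Omega'$.
Hence $\hat g\geq0$ in $\Omega'$.

On $\Omega'\cap B_{R+\ell+\eta_0}$ we compare $\hat g$ with
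\begin{equation*}
	\psi(x):=\tfrac15\big(e^{-\gamma_+(|x|-R+\eta)/\e}-e^{-\gamma_+(\ell+\eta_0+\eta)/\e}\big).
\end{equation*}
This is a subsolution, it is at most $\frac15$, and it vanishes on the outer sphere.
Since $x\cdot n>0$, it satisfies $\partial_n\psi\leq0$ on the relevant part of $\partial\Omega$.
So $\hat g\geq\psi$.
Within distance $\e$ of a point of $\partial\Omega\cap\partial B_{R+\ell}$, we deduce that $g\geq c\,e^{-\gamma_+(\ell+\eta)/\e}$.

Combining this with \eqref{tailup}, we obtain
\begin{equation*}
	\int_{\partial\Omega}\pi\,\nu\cdot n\geq\e^Ce^{-2\gamma_+(\ell+\eta)/\e}-\e^{-C}e^{-2\gamma_-(\ell+\eta_0-\eta)/\e}-\e^{-C}D.
\end{equation*}
Choose $\eta$ and $\gamma_\pm$ so that $2\gamma_+(\ell+\eta)$ is smaller than both $A$ and $2\gamma_-(\ell+\eta_0-\eta)$.
The first term then dominates the other two and is much larger than $\sqrt D$.
This contradicts \eqref{force}.
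\end{proof}

\begin{thm}\label{thm:sharp}
In the setting of Theorem \ref{thm:slow}, assume \eqref{geom}.
Then, for every $A>2\sqrt2\,\dist(B,\partial\Omega)$,
\begin{equation*}
	\liminf_{\e\to0}\ \sup_{0\leq t\leq\exp(A/\e)}\|u^\e(\cdot,t)-v\|_{L^1}>0.
\end{equation*}
\end{thm}

\begin{proof}
Suppose that the supremum tends to zero along a subsequence, and let $t_\e:=e^{A/\e}$.
Choose $A_1\in(0,A_*)$ with $A+A_1>2A_*$, and define $G$ and $T_\e$ as in the proof of Theorem \ref{thm:slow}.
The solutions are bounded in $L^4$, so they converge to $v$ in the weak norm as well, uniformly on $[0,t_\e]$.
Hence $T_\e>t_\e$ for small $\e$.
By \eqref{relax},
\begin{equation*}
	\int_{t_\e/2}^{t_\e}D\,dt\leq G(t_\e/2)\leq Ce^{-A_1/\e}.
\end{equation*}
There is thus a time in $[t_\e/2,t_\e]$ at which $D\leq Ce^{-(A+A_1)/\e}$.
The solutions at these times form an admissible sequence, which contradicts Proposition \ref{prop:force}.
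\end{proof}

\end{document}
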